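# Universality of the continuum random tree for uniform spanning trees, down to the critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the uniform spanning tree of a bounded-degree vertex-transitive graph converges to the Brownian continuum random tree, in the Gromov–Hausdorff–Prokhorov topology, whenever the relaxation time is small compared with the intersection time of two random walks. This includes the four-dimensional torus, where we also find the exact scaling constant and the limit law of the diameter. Above the critical dimension we prove the same convergence with no symmetry assumption, for instance on all regular expanders.

## 1. Introduction

Let $\mathcal T$ be the uniform spanning tree of a connected graph with $N$ vertices, $d$ its graph metric, and $\mu$ the uniform measure on the vertices. On the complete graph, $(\mathcal T,d/\sqrt N,\mu)$ converges to Aldous's continuum random tree (CRT) [2]. We normalize the CRT so that the distance between two random points has tail $e^{-x^2/2}$. The question is for which graphs this limit persists.

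### Previous results

- Peres and Revelle [18] proved convergence of the distances between finitely many random points. They assumed vertex-transitivity, a bounded sum $\sum_{t\le\sqrt N}(t+1)p_t(x,x)$, and mixing time at most $N^{1/2-\varepsilon}$.
- Schweinsberg [20] proved the same convergence on $\mathbb Z_n^4$, at scale $\gamma_nn^2(\log n)^{1/6}$ for an unidentified sequence $\gamma_n\asymp1$.
- Archer, Nachmias and Shalev [4] proved Gromov–Hausdorff–Prokhorov (GHP) convergence under the assumptions of [18]. They left $\mathbb Z_n^4$ as an open problem.
- Without transitivity, Michaeli, Nachmias and Shalev [17] proved that the diameter has order $\sqrt N$ under analogous assumptions. Archer and Shalev [5] obtained the CRT for dense graphs.

On the infinite lattice $\mathbb Z^4$, Hutchcroft and Sousi [10] found logarithmic corrections to tail exponents, and Liu [13] proved a local Gromov-weak limit. Cai [8] proved that the mean distance is at least $\sqrt N-1$ on every finite transitive graph.

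### New results

We allow positive conductances, in which case $\mathcal T$ is the weighted spanning tree. Let $P$ be the lazy random walk, with $P(x,x)=1/2$, transition probabilities $p_t$ and stationary law $\pi$. Let $0=\lambda_0<\lambda_1\le\dots\le\lambda_{N-1}\le1$ be the eigenvalues of $I-P$. Put
$$T=\Big(\sum_{j\ge1}\lambda_j^{-2}\Big)^{1/2},\qquad \beta(x)=\sum_{t\ge0}(t+1)\big(p_t(x,x)-\pi(x)\big).$$
Then $\sum_x\beta(x)=T^2\ge N-1$. On transitive graphs, $T$ is comparable to the intersection time of two independent walks [19].

Consider a sequence of networks satisfying the mean-field condition
$$\omega:=\lambda_1T\longrightarrow\infty,\tag{MF}$$
and one of the following, with a fixed constant $C_0$.

**(A)** $C_0^{-1}\le N\pi(x)\le C_0$ and $\beta(x)\le C_0$ for all $x$.

**(B)** The network is vertex-transitive, and $p_t(x,x)\le C_0\big(t^{-2}+N^{-1}(T/t)^{3/2}\big)$ for $1\le t\le T$.

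**Theorem 1.** *Assume (MF) and either (A) or (B). Let $D_*=\sqrt{2/\pi}\;\mathbb E\,d(x,y)$, with $x,y$ independent uniform vertices. Then $(\mathcal T,d/D_*,\mu)$ converges in law to the CRT in the GHP topology. The rescaled diameter converges in law and with all moments. Under (A), $D_*\asymp\sqrt N$.*

Conditions (MF) and (A) follow from the assumptions of [4, 17, 18], and require no symmetry. Since $\beta(x)\le\lambda_1^{-2}$, they hold for all expanders with comparable degrees.

For transitive graphs of bounded degree, (B) is automatic.

**Theorem 2.** *For connected vertex-transitive graphs of uniformly bounded degree, (MF) alone implies the convergence in Theorem 1. In particular, the convergence holds whenever the diameter of the graph is $o(N^{1/4})$.*

**Theorem 3.** *On $\mathbb Z_n^4$ the convergence in Theorem 1 holds, and*
$$D_*\sim\frac{2\sqrt3\,\alpha}{\pi}\,n^2(2\log n)^{1/6}.$$
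*Here $\alpha$ is the Lawler–Sun–Wu constant: the first $k$ steps of simple random walk on $\mathbb Z^4$ contribute asymptotically $\alpha k(\log k)^{-1/3}$ edges to its loop-erasure.*

We do not prove a converse to these theorems.

### Method

We use the Aldous–Broder algorithm throughout. The key observation is that several maximal functionals of the Aldous–Broder tree are exactly subadditive in time. A bound holding with probability $1/2$ therefore gives an exponential tail. This permits an induction on scales showing that every long path has substantial capacity, without knowing any logarithmic exponent. The mass measure is then identified by exchangeability.

Cutting walks into nearly independent blocks comes from [18, 20], and was applied to the Aldous–Broder chain in [3]. Pruning paths of large capacity with fresh random walk comes from [9]. Other borrowed arguments are credited where they appear.

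## 2. Random walk estimates

We suppress the index of the sequence, and all statements are for large index. "With high probability" means with probability $1-o(1)$. Times are integers, rounded down if necessary, and *dyadic* means a power of two.

On a transitive network $\beta\equiv T^2/N$. By passing to subsequences, it suffices to prove Theorem 1 in two cases:

- the **bounded case**: (A) holds, so that $T^2\asymp N$;
- the **critical case**: (B) holds and $T^2/N\to\infty$.

Unless a starting point is given, $X$ is the stationary walk indexed by $\mathbb Z$. Its time reversal has the same law. In the critical case we write $p_t=p_t(x,x)$, so that $p_t(x,y)\le p_t$. In that case, automorphism-invariant functionals of non-overlapping pieces of the walk are independent.

Fix dyadic scales
$$\tau\asymp T\omega^{-1/2},\qquad h\asymp T\omega^{-1/3},\qquad r\asymp T\omega^{-1/4}.$$
Let $\varphi_j$ be orthonormal eigenfunctions in $L^2(\pi)$. In both cases $\sum_{j\ge1}\lambda_j^{-2}\varphi_j(x)^2=\beta(x)/\pi(x)\le CT^2$. Since $\lambda_1\tau\asymp\sqrt\omega$, the spectral expansion gives
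$$\left|\frac{p_t(x,y)}{\pi(y)}-1\right|\le C\omega^2e^{-c\sqrt\omega}=o(1/\omega)\qquad(t\ge\tau).\tag{2.1}$$

Put $B(t)=\max_x\sum_{s\le t}(s+1)p_s(x,x)$. Return probabilities decrease, so $B(2t)\le4B(t)$. The spectral expansion also gives
$$B(2T)\le CT^2/N,\qquad\text{and in the critical case }\ B(\tau)\sim T^2/N.\tag{2.2}$$

In the critical case we have
$$t^2p_t\le C\big(1+B(t)\sqrt{t/T}\big)\qquad(1\le t\le T).\tag{2.3}$$
To see this, write $\beta=T^2/N$, so that (B) reads $t^2p_t\le C_0(1+\beta\sqrt{t/T})$. This gives (2.3) if $t\le T/\beta^2$ or $t\ge\tau$. For $t$ between these values, summing (B) gives $B(\tau)-B(t)\le C\beta\sqrt{\tau/T}=o(\beta)$. Hence $B(t)\sim\beta$, and (2.3) follows.

Summing (B) up to $\tau$ also gives $\beta\le C\log T$. Thus $T=o(N)$ in both cases.

Define
$$\operatorname{cap}_s(U)=\mathbb P(X[0,s]\cap U\ne\emptyset),\qquad \operatorname{cap}=\operatorname{cap}_T.$$
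Applying (2.1) on alternate intervals gives
$$\mathbb P_x(X[0,t]\cap U=\emptyset)\le\exp\big(-\lfloor t/2s\rfloor\operatorname{cap}_s(U)/2\big)\qquad(s\ge\tau).\tag{2.4}$$

The proof of the next lemma follows [19].

**Lemma 2.1.** *On a transitive network, let $X,Y$ be independent walks with arbitrary initial laws. For time intervals $I,J$ and $s\ge0$,*
$$\mathbb P\big(X(I)\cap Y(J)\neq\emptyset\big)\le\frac{16}{B(s)}\sum_{i\in I+[0,s]}\ \sum_{j\in J+[0,s]}\mathbb P(X_i=Y_j).$$

*Proof.* Let $U_i=\sum_{0\le a,b\le s}p_b(X_i,X_{i+a})$. Given $X_i$, its mean is $u=\sum_{a,b\le s}p_{a+b}\ge B(s)$. The Markov property and $p_t(x,y)\le p_t$ bound its second moment by $2u^2$. Call $i$ *good* if $U_i\ge u/2$. By the Paley–Zygmund inequality this has probability at least $1/8$.

Condition on $Y$ and stop $X$ at its first visit to $Y(J)$ during $I$. This shows that, given an intersection, $Y(J)$ contains $X_i$ for some good $i\in I$ with probability at least $1/8$.

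Now condition on $X$ instead, and stop $Y$ at its first visit during $J$ to such a point. From then on, the expected number of intersections counted in the sum is at least $u/2$. ∎

Consequently, if $Y$ is stationary and independent of $X$, then
$$\mathbb P_x\big(X[0,s]\cap Y[0,t]\ne\emptyset\big)\le Cst/T^2\qquad(s,t\ge\tau).\tag{2.5}$$
In the bounded case this is a union bound. In the critical case it follows from Lemma 2.1 and (2.2).

A *loop* is a time interval $[i,j]$ with $i<j$ and $X_i=X_j$. Dividing time into intervals of length $\tau$ and using (2.1) and (2.5), we get
$$\mathbb P_x\big([0,t]\text{ contains a loop longer than }2\tau\big)\le Ct^2/T^2.\tag{2.6}$$

## 3. First-entrance trees and cut times

For $I=[a,b]$, let $\mathcal A(I)$ be the tree on $X(I)$, rooted at $X_a$, in which a vertex first visited at time $t>a$ has parent $X_{t-1}$. We give that edge the *time* $t-\frac12$. By the Aldous–Broder theorem [1, 7], for every starting vertex the unrooted tree $\mathcal A[0,\infty)$ has the law of $\mathcal T$. We take $\mathcal T=\mathcal A[0,\infty)$.

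A *ray* is a path each of whose steps goes from a vertex to its parent. Its length $|\gamma|$ is its number of edges. Edge times decrease along a ray. The definition gives the following splitting property.

**(S)** If $a\le b\le c$, then $\mathcal A[a,b]\subset\mathcal A[a,c]$. The ray in $\mathcal A[a,c]$ from $v\in X[b,c]$ follows $\mathcal A[b,c]$ until it meets $X[a,b]$, and then follows $\mathcal A[a,b]$. In particular, for $J\subset I$, the edges of a ray of $\mathcal A(I)$ with times in $J$ form a ray of $\mathcal A(J)$.

The *spine* of $[a,b]$ is the ray from $X_b$ to $X_a$. It is the loop-erasure of the reversed walk, and we write $\ell[a,b]$ for its length. The *core* $\Gamma_s[a,b]$ is the part of the spine with times in $[a+s,b-s]$.

A time $u\in I$ is a *cut time* of $I$ if it is interior to no loop contained in $I$. Then $\mathcal A[a,b]$ consists of $\mathcal A[a,u]$ and $\mathcal A[u,b]$ glued at $X_u$. Call $I$ *$s$-tame* if its consecutive cut times are at most $s$ apart. All its loops then have length at most $s$. Gluing at cut times near the two ends of $J$ gives:

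**(T)** Suppose $I$ is $s$-tame and $J\subset I$. A ray of $\mathcal A(I)$ that starts at a vertex visited at or after $\max J$, and ends at a vertex visited at or before $\min J$, contains $\Gamma_s(J)$.

Put $q(s,t)=\max_x\mathbb P_x([0,t]\text{ is not }s\text{-tame})$.

Call $u$ *$t$-free* if $X_{u-i}\ne X_{u+j}$ for all $(i,j)\in[0,t]^2\setminus\{(0,0)\}$. Let $f(t)$ be the probability of this event, which decreases in $t$. Each $t$-free time in $[0,t)$ contributes an edge to the spine, so
$$\mathbb E\,\ell[0,t]\ge tf(t).\tag{3.1}$$

Let $\Delta(t)$ be the probability that $X_{-i}=X_j$ for some $(i,j)\in[0,2t]^2\setminus[0,t]^2$. Among the pairs in $[0,2t]^2$ with $X_{-i}=X_j$, choose one maximizing $i+j$. The Markov property at times $-i$ and $j$ gives
$$1-\Delta(t)\le\sum_{i,j\le t}\sum_x\pi(x)p_{i+j}(x,x)\,\mathbb P(0\text{ is }t\text{-free}\mid X_0=x)\le B(2t)f(t).\tag{3.2}$$
In the bounded case, (2.6) therefore gives $f(t)\ge c$ for all $t\le cT$.

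**Lemma 3.1.**

*(i) In the critical case, given a dyadic $K$ and $\varepsilon>0$, there are $b_0,c_0>0$ such that every dyadic $t\le c_0T$ with $B(t)\ge b_0$ satisfies*
$$q(t/8,K^2t)\le\varepsilon,\qquad B(Kt)\le2B(t),\qquad f(t)\ge\frac1{8B(t)}.$$

*(ii) In both cases, $q(h,t)\le Ct^2/T^2$ for $h\le t\le2T$.*

*Proof.* (i) It suffices to prove the conclusions along any subsequence with $t=o(T)$ and $b:=B(t)\to\infty$. Put $e(u)=1/B(u)+\sqrt{u/T}$. Lemma 2.1 and (2.3) give
$$\Delta(u)\le Ce(u),\qquad B(2u)-B(u)\le CB(u)e(u).$$

Let $L=\lfloor\sqrt b\rfloor$. Over the $L$ dyadic scales below $t$, the function $B$ decreases by at most $C(L+b\sqrt{t/T})=o(b)$. Since $B(1)=2$, these scales all exceed $1$. Hence
$$\sum_{\substack{u\text{ dyadic}\\2^{-L}t\le u\le K^2t}}e(u)=o(1).\tag{3.3}$$
Together with (3.2), this proves the second and third assertions.

Choose a dyadic $k\in[b^2,2b^2)$. At least $c\sqrt b/\log b$ of the scales $2^{-L}t(4k)^i$, $i\ge0$, lie below $t/16$. On these scales $f$ takes values in $[1/(8b),1]$. By the pigeonhole principle, two consecutive ones, $s$ and $s'=4ks$, satisfy $f(s')/f(s)\to1$.

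We now use a second-moment argument as in [20, §2.5]. Among the times $2s,4s,\dots,2ks$, let $Y$ be the number that are $s$-free, and let $Z\le Y$ be the number that are $s'$-free. The variable $Y$ is binomial with mean $kf(s)\to\infty$. Therefore
$$\mathbb P(Z>0)\ge(\mathbb EZ)^2/\mathbb EY^2\to1.$$

For dyadic $u\ge s'$, a loop of length in $(u,2u]$ that meets $[0,s']$ contains a multiple of $u$ in $[-2u,3u]$. Viewing the walk from that time bounds the probability of such a loop by $6(\Delta(u/2)+\Delta(u))$. By (3.3), with high probability no loop of length in $(s',K^2t]$ meets $[0,s']$.

Thus any given window of length $t/16$ in $[0,K^2t]$ contains a cut time with high probability. A union bound over $16K^2$ windows finishes the proof.

(ii) With probability at least $c$, some time in $[2\tau,3\tau]$ is interior to no loop of length at most $2\tau$. This follows from $f(2\tau)\ge c$ in the bounded case, and from (i) with $t=\tau$ in the critical case.

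This event depends only on $X[0,5\tau]$. By (2.1), from any starting point, a window of length $h/2$ contains such a time except with probability $e^{-ch/\tau}$. Sum over windows, use $h/\tau\asymp\omega^{1/6}$, and exclude longer loops by (2.6). ∎

## 4. Lengths and capacities of rays

Define
$$W(I)=\max\Big\{\big(\textstyle\sum_i|\gamma_i|^2\big)^{1/2}:\ \gamma_i\text{ edge-disjoint rays of }\mathcal A(I)\Big\},$$
$$\Phi_\kappa(I)=\max\{|\gamma|:\ \gamma\text{ a ray of }\mathcal A(I),\ \operatorname{cap}(\gamma)\le\kappa\},$$
with $\max\emptyset=0$. Both $\ell$ and $\Phi_\kappa$ are at most $W$.

**Lemma 4.1.** *Let $F$ be $W$, $\Phi_\kappa$, or the height of $\mathcal A$. Then $F[a,c]\le F[a,b]+F[b,c]$. If $t\le\infty$ and $\max_x\mathbb P_x(F[0,t]>y)\le\frac12$, then for all integers $k\ge1$,*
$$\max_x\mathbb P_x\big(F[0,t]>k(y+1)\big)\le2^{-k}.$$

*Proof.* Subadditivity follows from (S), using Minkowski's inequality for $W$ and monotonicity of capacity for $\Phi_\kappa$. The process $F[0,s]$ is nondecreasing in $s$, with increments at most $1$. Stop when it first exceeds $y$, apply subadditivity and the strong Markov property, and iterate. ∎

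Put $m(t)=\max_x\mathbb E_xW[0,t]$. This function is nondecreasing and subadditive, and $\frac12\le m(t)\le t$ for $t\ge1$. Lemma 4.1 gives $\mathbb E_xW[0,t]^2\le Cm(t)^2$ with an absolute constant.

The next proof localizes the symmetry argument of Lyons, Peres and Schramm [15].

**Lemma 4.2.** *There is $c_1>0$ such that, if $8u\le s\le T$ and $q(u,8u)\le c_1$, then*
$$\mathbb P\big(\operatorname{cap}_s(\Gamma_u[0,8u])\ge c_1us/T^2\big)\ge c_1.$$

*Proof.* Reverse time, so that the spine is the chronological loop-erasure $\mathrm{LE}(X[0,8u])$. Let $Y$ be an independent stationary walk. Let $Z$ count the pairs $(i,j)\in[3u,5u]\times[0,s/2]$ with $X_i=Y_j$. Then
$$\mathbb E[Z\mid X]\asymp us/N,\qquad \mathbb EZ^2\le C(us/N)B(s)\le CusT^2/N^2.$$

For such a pair, list in path order the vertices of $\mathrm{LE}(X[0,i])$ that lie in $X[i-u,i]$. Let $x$ be the first vertex of the list that belongs to $X[i,i+u]$, and $y$ the first that belongs to $Y[j,j+u]$. Given the two pasts, $x$ and $y$ are independent and identically distributed. So the number $Z'$ of pairs for which $y$ is not later than $x$ satisfies $\mathbb EZ'\ge\mathbb EZ/2$.

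Suppose $[0,8u]$ is $u$-tame. Then $x$ is the first vertex of $\mathrm{LE}(X[0,i])$ that belongs to $X[i,8u]$, so the path up to $x$ is never erased. For a pair counted by $Z'$, the vertex $y$ therefore lies on the spine. Its last visit is in $[2u,6u]$, so it lies on the core. Hence
$$\operatorname{cap}_s(\Gamma_u[0,8u])\ge\mathbb P(Z'>0\mid X)\ge\frac{\mathbb E[Z'\mid X]^2}{\mathbb E[Z^2\mid X]}.$$

Since $\mathbb E[Z'\mid X]\le C\,\mathbb EZ$, we have $\mathbb E[Z'\mid X]\ge\mathbb EZ/4$ with probability at least $c$. Markov's inequality for the denominator finishes the proof. ∎

The following proposition is the main estimate.

**Proposition 4.3.**

*(a) We have $m(h)=o(m(r))$ and $\mathbb E\,\ell[0,r]\ge c\,m(r)$. In the bounded case $m(r)\asymp r$.*

*(b) For $1/T\le\kappa\le1$,*
$$1+\max_x\mathbb E_x\Phi_\kappa[0,T]\le C\sqrt\kappa\;m(T).$$

*Proof.* **Step 1: an energy bound.** Put $g=\sum_{s\le T}p_s$. The second-moment method for the number of visits to $U$ gives
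$$\operatorname{cap}(U)\ge\frac{cT|U|^2}{N\sum_{x,y\in U}g(x,y)}.\tag{4.1}$$
For $U\subset X[0,t]$ and $1\le t\le T$, the double sum is at most $C\sum_{0\le i\le j\le t}g(X_j,X_i)$. From any starting point, this has mean at most $CtB(2T)\le CtT^2/N$. Therefore
$$\mathbb E_x\Phi_\kappa[0,t]\le C\sqrt{\kappa tT}.\tag{4.2}$$

In the bounded case, (3.1) gives $ct\le\mathbb E\ell[0,t]\le m(t)\le t$ for $t\le cT$. Both (a) and (b) follow. From now on we are in the critical case.

**Step 2: growth of $m$.** Suppose $I=[0,Kt]$ is $t$-tame, and divide it into blocks $I_1,\dots,I_K$ of length $t$. Every ray consists of a part off the spine followed by a part of the spine. The first part has its times between two consecutive cut times, hence in at most two blocks. Thus
$$W(I)\le\ell(I)+\Big(2\sum_iW(I_i)^2\Big)^{1/2}.$$
If $q(t,Kt)\le\varepsilon$, taking expectations gives
$$m(Kt)\le\mathbb E\ell[0,Kt]+C\sqrt K\,m(t)+C\sqrt\varepsilon\,m(Kt).\tag{4.3}$$

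If $[0,K^2t]$ is $t$-tame, then by (T) its spine contains the core $\Gamma_t$ of each of its $K$ blocks of length $Kt$. So $q(t,K^2t)\le\varepsilon$ implies
$$m(K^2t)\ge K\big(\mathbb E\ell[0,Kt]-2m(t)-C\sqrt\varepsilon\,m(Kt)\big).\tag{4.4}$$
The constants in (4.3) and (4.4) are absolute.

Fix a large dyadic $K\ge256$ and a small $\varepsilon$, depending only on $c_1$. Take $b_0>2$ and $c_0$ from Lemma 3.1(i). Let $t_0$ be the least dyadic number with $B(t_0)\ge b_0$. Then $B(t_0)\le4b_0$ and $t_0\le\tau$. For dyadic $t\in[t_0,c_0T]$, (4.3) and (4.4) show that
$$m(Kt)\ge\tfrac K4m(t)\quad\Longrightarrow\quad m(K^2t)\ge\tfrac K4m(Kt).$$

To start this induction, note that (3.1) and Lemma 3.1(i) give, for each fixed $j$,
$$m(K^jt_0)\ge\frac{(K/2)^jt_0}{32b_0},\qquad\text{whereas}\qquad m(t_0)\le t_0.$$
So the premise holds at $t=K^jt_0$ for some $j\le1+\log_2(32b_0)$, and then at all later scales up to $c_0T$. Monotonicity and subadditivity handle bounded ratios of scales. Since $K/4\ge K^{3/4}$, we obtain
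$$m(t')\ge c(t'/t)^{3/4}m(t)\quad(t_0\le t\le t'\le T),\qquad m(t_0)\ge ct_0.\tag{4.5}$$

In particular $\sqrt{r/h}\,m(h)=o(m(r))$. Applying (4.3) with block length $h$, with $r/h$ blocks and with error $q(h,r)=o(1)$ proves (a).

**Step 3: rays of small capacity.** Put $\phi(t)=1+\mathbb E\Phi_\kappa[0,t]$. Let $t_1$ be the least dyadic number with $t_1\ge t_0$ and $c_1t_1/(8T)>\kappa$. If $t_1>c_0T$, then $\kappa\ge c$ and (b) follows from $\Phi_\kappa\le W$.

Otherwise take a dyadic $t\in[t_1,c_0T]$, and divide $[0,Kt]$ into $K$ blocks. By Lemma 4.2, their cores $\Gamma_{t/8}$ have capacity greater than $\kappa$ independently, each with probability at least $c_1$. Using also Lemmas 3.1 and 4.1, the following hold together with probability at least $1/2$:

- $[0,Kt]$ is $(t/8)$-tame;
- among any $C\log K$ consecutive blocks, one has a core of capacity greater than $\kappa$;
- $\Phi_\kappa\le C\phi(t)\log K$ on every block.

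By (T), a ray of capacity at most $\kappa$ cannot cross a block whose core has larger capacity. Its length is therefore at most $C(\log K)^2\phi(t)$, with $C$ depending only on $c_1$. Lemma 4.1 converts this into a bound on the mean:
$$\phi(Kt)\le C'(\log K)^2\phi(t)\le K^{1/4}\phi(t),$$
since $K$ is large. Iterating and using (4.5),
$$\frac{\phi(T)}{m(T)}\le C\sqrt{\frac{t_1}T}\;\frac{\phi(t_1)}{m(t_1)}.$$
If $t_1>t_0$, then $t_1\le C\kappa T$ and $\phi(t_1)\le3m(t_1)$. If $t_1=t_0$, use (4.2) and $m(t_0)\ge ct_0$. In either case the right side is at most $C\sqrt\kappa$. ∎

## 5. Tightness

Write $\mathsf m=m(T)$. Proposition 4.3(b) with $\kappa=1/T$ gives $\mathsf m\ge c\sqrt T$.

**Proposition 5.1.** *For every $\varepsilon>0$,*
$$\lim_{M\to\infty}\limsup\ \mathbb P\Big(\max_vd\big(v,X[0,MT]\big)>\varepsilon\mathsf m\Big)=0.$$

We use the following counting fact. The *$l$-net* of a rooted tree is the set of vertices whose depth is divisible by $l$ and which have a descendant $l$ generations below. Paths to such descendants are edge-disjoint for distinct net vertices. So the $l$-net of $\mathcal A(I)$ has at most $(W(I)/l)^2$ elements. Every ray of length $2l$ meets the net. Every ray of length $3l$ contains a ray of length $l$ starting in the net.

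*Proof.* Fix a dyadic $S\asymp T$, with $S/T$ bounded by a sufficiently small constant. Let $K$ be dyadic with $K_0\le K\le T^2$, where $K_0$ is large. Put
$$\delta=1/24,\qquad\kappa=K^{\delta-1},\qquad I_a=[(a-1)S,aS]\quad(K<a\le2K).$$
Call an event *likely* if it fails with probability at most $Ce^{-cK^\delta}$. We show that it is likely that
$$\max_{v\in X[0,2KS]}d\big(v,X[0,KS]\big)\le CK^{-1/8}\mathsf m.\tag{5.1}$$

**Step 1: single blocks.** Apply Proposition 4.3(b) with threshold $K^{-1/2}\ge\max(\kappa,1/T)$. It gives $K^{-1/4}\mathsf m\ge c$. With Lemma 4.1, it also shows that it is likely that
$$W(I_a)\le K^\delta\mathsf m,\qquad\Phi_\kappa(I_a)\le K^{\delta-1/4}\mathsf m\qquad\text{for all }a.\tag{5.2}$$

Let $\mathcal N_a$ be the $\lceil\mathsf m/K^2\rceil$-net of $\mathcal A(I_a)$ if $\mathsf m\ge K^2$. Otherwise let $\mathcal N_a=X(I_a)$, which then has at most $S+1\le C\mathsf m^2\le CK^4$ elements. On (5.2) we have $|\mathcal N_a|\le CK^5$, and $\mathcal N_a$ meets every ray of $\mathcal A(I_a)$ of length at least $4\mathsf m/K^2$.

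**Step 2: a ray of small capacity uses few blocks.** Let $\mathcal F_a$ be generated by the walk from time $(a-1)S$ onwards. Fix $b$, condition on $\mathcal F_b$, and fix $v\in X(I_b)$.

For $a\le b$, let $\eta_a$ be the ray from $v$ to the root of $\mathcal A(I_a\cup\dots\cup I_b)$. Let $\eta_a^*$ be its longest initial segment of capacity at most $\kappa$, possibly empty. Call $a<b$ *active* if $X(I_a)$ meets $\eta^*_{a+1}$.

If $a$ is inactive, (S) gives $\eta_a^*=\eta_{a+1}^*$. So (2.1) yields
$$\mathbb P(a\text{ inactive},\ a-1\text{ active}\mid\mathcal F_{a+1})\le2\kappa.\tag{5.3}$$

We also claim that
$$\mathbb P(a-1\text{ inactive}\mid\mathcal F_{a+1})\ge c.\tag{5.4}$$
By (2.1) and Lemmas 3.1 and 4.2, the following hold together with conditional probability at least $c_1/2-C(S/T)^2-4\kappa\ge c$:

- $I_{a-1}\cup I_a$ is $h$-tame;
- $X[(a-2)S,\,aS-\tau]$ avoids $\eta_{a+1}^*$;
- the core $\Gamma_{S/16}$ of the middle half of $I_a$ has capacity greater than $\kappa$.

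On this event, if $a$ is inactive then so is $a-1$. If $a$ is active, then $\eta_a$ enters $\mathcal A(I_a)$ at a vertex of $\eta_{a+1}^*$ visited after time $aS-\tau$. By (T) it then traverses the core. Hence
$$\eta_a^*\subset\eta_{a+1}^*\cup X[aS-3S/4,\ aS].$$
The first two conditions show that $X(I_{a-1})$ avoids this set. This proves (5.4).

By (5.4), it is likely that every run of active blocks has length at most $K^\delta$. Splitting (5.3) by parity bounds the number of runs by one plus two variables, each dominated by $\mathrm{Bin}(K,2\kappa)$. So it is likely that at most $CK^{2\delta}$ blocks are active. By a union bound, this is likely to hold for all $b$ and all $v\in\mathcal N_b$ simultaneously.

Now let $\gamma$ be a ray of $\mathcal A[KS,2KS]$ with capacity at most $\kappa$. Split it into pieces according to the blocks. The pieces preceding the first one that meets its own net have total length at most $4\mathsf m/K$.

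Suppose that first piece contains $v\in\mathcal N_b$, and that $\gamma$ has a piece in block $a<b$. The part of $\gamma$ from $v$ to the start of that piece is an initial segment of $\eta_{a+1}^*$ ending in $X(I_a)$. So $a$ is active. With (5.2), we conclude that
$$|\gamma|\le4\mathsf m/K+CK^{3\delta-1/4}\mathsf m\le CK^{-1/8}\mathsf m.$$

**Step 3: pruning.** Choose an integer $l\asymp K^{-1/8}\mathsf m$ exceeding this bound. On the likely events above, every ray of length $l$ in $\mathcal A[KS,2KS]$ has capacity greater than $\kappa$. By (5.2) and subadditivity, the $l$-net of this tree has at most $K^3$ elements.

Condition on $X[KS,\infty)$ and apply (2.4) backwards in time. It is likely that $X[0,KS]$ meets every ray of length $l$ starting in the net. It then meets every ray of length $3l$, and (S) gives (5.1).

Finally, (4.1) and (2.2) give $\operatorname{cap}(\{v\})\ge c/T$. By (2.4), the walk has visited every vertex by time $T^2S$, except with probability $Ne^{-cT}=o(1)$. Sum (5.1) over dyadic $K\in[K_0,T^2]$ and let $K_0\to\infty$. ∎

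## 6. Proof of Theorem 1

Let $\Gamma=\Gamma_h[0,r]$ and put
$$\bar\ell=\mathbb E|\Gamma|,\qquad\theta=\mathbb E\operatorname{cap}_r(\Gamma),\qquad D=\bar\ell/\sqrt\theta.$$
By (2.5) and Lemma 4.2 with $u=r/8$, we have $\theta\asymp r^2/T^2$. Proposition 4.3(a) gives $\bar\ell\asymp m(r)$. Hence $D\asymp(T/r)m(r)\ge c\,\mathsf m$, and $D\asymp\sqrt N$ in the bounded case.

We use Aldous's line-breaking construction [2]. Take a unit-intensity Poisson process $(x_i,y_i)$ on $\{0<x<y\}$, with $y_1<y_2<\cdots$. Cut $[0,\infty)$ at the $y_i$, and attach $(y_i,y_{i+1}]$ at $x_i$. Let $\mathcal R_M$ be the tree made from $[0,M]$, with normalized length measure. Almost surely, the $\mathcal R_M$ increase to a tree with compact completion, and they converge in GHP distance to the CRT.

### 6.1 The metric

Fix $M\ge1$. Put $k=\lceil M/\sqrt\theta\rceil$ and $t=k(r+h)\asymp MT$. Divide $[0,t]$ into alternating *blocks* $J_1,\dots,J_k$ of length $r$ and *gaps* $G_1,\dots,G_k$ of length $h$. The *margins* of a block are its first and last subintervals of length $h$.

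Let $Z_i$ be the walk on $J_i$, and $\Gamma_i=\Gamma_h(J_i)$. By (2.1), the family $(Z_1,\dots,Z_k,X[t,\infty))$ is within total variation $o(1)$ of a family of independent stationary walks. We call the latter the *independent model*.

In that model, for $i\neq j$ and any fixed set $U$,
$$\mathbb P(Z_i\text{ meets both }U\text{ and }Z_j)\le C\theta\operatorname{cap}_r(U).\tag{6.1}$$
Indeed, $Z_i$ must meet $Z_j$ at or after its first visit to $U$, or at or before its last visit. Apply the strong Markov property and (2.5), reversing time in the second case. Taking $U$ to be a third block shows that a given block meets two other given blocks with probability at most $C\theta^2$.

Call $i\ne j$ *linked* if $Z_i$ meets $Z_j$. Call $i$ *special* if it is linked to some index. By (2.5), the number of special indices is tight. The following hold with high probability.

1. Each $J_i\cup G_i\cup J_{i+1}\cup G_{i+1}$ is $h$-tame. By Lemma 3.1, this fails with probability $O(k\theta)$.
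2. No loop in $[0,t]$ longer than $h$ has an endpoint in a gap or margin. On event 1, the endpoints of such a loop lie in nonadjacent intervals $J_i\cup G_i$. So by (2.1) and (2.5), the additional failure probability is $O(k^2hr/T^2)$.
3. No index is linked to two others, consecutive indices are not linked, and $k$ is not special. This fails with probability $O(k^3\theta^2+k\theta)+o(1)$.

Moreover, the following three quantities are $o(D)$ in probability:
$$\max_jW(J_j),\qquad\max_a\Big|\sum_{j\le a}(|\Gamma_j|-\bar\ell)\Big|,\qquad\sum_{I\text{ a gap or margin}}W(I).\tag{6.2}$$
In the independent model the first two have $L^2$ norm at most $C\sqrt k\,m(r)$. The third has mean at most $3k\,m(h)$.

For $i<j$ put $\xi_{ij}=\mathbf 1\{\Gamma_j\cap Z_i\ne\emptyset\}$. Define a tree $\mathsf T$ on $\{0,\dots,k\}$ as follows. The parent of $j$ is $j-1$, unless $\xi_{ij}=1$ for some $i$. In that case it is $i-1$ for the least such $i$. Give each edge length $\sqrt\theta$, and write $d_{\mathsf T}$ for the resulting metric.

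In the independent model each $\xi_{ij}$ has mean $\theta$ and is independent of the indicators that do not involve $i$ or $j$. Two indicators sharing an index are both $1$ with probability at most $C\theta^2$. By the Chen–Stein theorem [6, Theorem 2], the family is within total variation $O(k^3\theta^2)=o(1)$ of independent Poisson variables of mean $\theta$.

So the points $(i\sqrt\theta,j\sqrt\theta)$ with $\xi_{ij}=1$ converge to the line-breaking Poisson process. Hence
$$(\mathsf T,d_{\mathsf T},\text{uniform})\Rightarrow\mathcal R_M\quad\text{in the GHP topology},\tag{6.3}$$
with the vertices $0$ and $k$ corresponding to the points $0$ and $M$.

We now compare $\mathsf T$ with $\mathcal A[0,t]$ on events 1–3. Choose $u_j\in G_j$ interior to no loop in $[0,t]$ of length at most $h$. Put $u_0=0$, $z_j=X_{u_j}$ and $E_j=[u_{j-1},u_j]$.

The set $X(E_j)$ meets $X[0,u_{j-1}]$ only at $z_{j-1}$ and, if $j$ is linked to some $i<j$, in $Z_j\cap Z_i$. By (T), the spine of $E_j$ consists of $\Gamma_j$ and edges with times in gaps or margins. By event 2, this spine meets $Z_i$ exactly when $\xi_{ij}=1$. Property (S) leaves two possibilities for the ray from $z_j$.

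- If all $\xi_{ij}$ vanish, it follows the spine of $E_j$ to $z_{j-1}$.
- If $\xi_{ij}=1$, it leaves that spine before reaching $z_{j-1}$. It enters $\mathcal A(E_i)$ at a vertex first visited before $z_i$, and follows that tree to $z_{i-1}$. This takes $o(D)$ steps in total.

Thus $\mathsf T$ is the genealogy of the vertices $z_j$. The distance $d(z_a,z_b)$ differs from the sum of the lengths of these connecting rays along the $\mathsf T$-path by at most twice the largest such length. That path consists of a tight number of runs of consecutive indices. So (6.2) gives
$$\max_{a,b}\big|d(z_a,z_b)/D-d_{\mathsf T}(a,b)\big|\to0\quad\text{in probability}.\tag{6.4}$$

The same description shows, uniformly, that:

- every vertex of $X[0,t]$ is within $o(D)$ of some $z_j$;
- every vertex of a nonspecial block $Z_j$ is within $o(D)$ of $z_j$;
- every vertex of $X(G_k)$ is within $o(D)$ of $z_k$.

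### 6.2 The measure

Let $\gamma_v$ be the ray from $v$ to the root of $\mathcal A[t,\infty)$. By (S), the projection $\operatorname{pr}(v)$ of $v$ onto the subtree $\mathcal A[0,t]$ of $\mathcal T$ is the first vertex of $\gamma_v$ in $X[0,t]$.

**Lemma 6.1.** *Uniformly in $v$, with high probability $\operatorname{pr}(v)$ belongs to a nonspecial block or to $X(G_k)$.*

*Proof.* Condition on $X[t,\infty)$ and fix $R>0$. Let $U$ be the shortest initial segment of $\gamma_v$ with $\operatorname{cap}_r(U)\ge R/k$, or all of $\gamma_v$ if there is none. Since $T=o(N)$,
$$\operatorname{cap}_r(U)\le R/k+Cr/N=O(1/k).$$
By (2.4), $\operatorname{cap}_h(U)\le C(h/r)\operatorname{cap}_r(U)=o(1/k)$. So with high probability the walk avoids $U$ during $G_1,\dots,G_{k-1}$. By (6.1), a special block meets $U$ with probability $O(k\theta)+o(1)=o(1)$.

If $U=\gamma_v$, then $\operatorname{pr}(v)\in U$. Otherwise some block meets $U$ with probability at least $1-e^{-R}-o(1)$, and then again $\operatorname{pr}(v)\in U$. Let $R\to\infty$. ∎

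Set $\iota(v)=i$ if the first vertex of $\gamma_v$ in $\bigcup_jZ_j$ exists and belongs to the nonspecial block $Z_i$. Let $\nu$ be either $\pi$ or $\mu$, and put
$$w_i=\nu(\iota=i),\qquad\sigma=\sum_iw_i\le1.$$

In the independent model, condition on the set of special indices and on the special blocks. This determines $\mathsf T$. The nonspecial blocks remain exchangeable, and so do their weights $w_i$.

Let $\mathsf S$ be a set of indices determined by $\mathsf T$, and let $\rho(\mathsf S)$ be the fraction of nonspecial indices that lie in $\mathsf S$. The mean and variance formulas for sampling without replacement give, in the original model,
$$\mathbb E\sum_{i\in\mathsf S}w_i\le\mathbb E\rho(\mathsf S)+o(1),\qquad\mathbb E\Big(\sum_{i\in\mathsf S}w_i-\sigma\rho(\mathsf S)\Big)^2\le\mathbb E\max_iw_i+o(1).\tag{6.5}$$

**Small balls have small mass.** Let $\varepsilon<1/4$ and $y\ge\sqrt\varepsilon$. In the line-breaking tree, the path from $y$ to $0$ enters $[0,\sqrt\varepsilon]$ either at its right endpoint or at a uniform point. That interval contains a cut with probability at most $\varepsilon/2$. So $y$ is within $2\varepsilon$ of $0$ with probability at most $C\sqrt\varepsilon$.

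If $d(X_0,v)\le\varepsilon D$, then also $d(X_0,\operatorname{pr}(v))\le\varepsilon D$. Apply Lemma 6.1, (6.3), (6.4) and the first part of (6.5), with $\nu=\pi$ and $\mathsf S$ the ball of radius $2\varepsilon$ about $0$. The vertices projecting to $X(G_k)$ contribute at most $\mathbb P(k\in\mathsf S)+o(1)$. We obtain
$$\limsup\ \mathbb E\,\pi\{v:d(X_0,v)\le\varepsilon D\}\le C\sqrt\varepsilon.$$

The root $X_0$ has law $\pi$ and is independent of the unrooted tree. So this expectation equals $\mathbb E\,\pi^{\otimes2}\{d\le\varepsilon D\}$. Since $\mu\le C\pi$,
$$\limsup\ \mathbb E\max_x\mu\{v:d(x,v)\le\varepsilon D/2\}^2\le C\sqrt\varepsilon.\tag{6.6}$$

**Conclusion.** Take $\nu=\mu$. Call a quantity *negligible* if it tends to zero in probability when we first take the limit along the sequence and then let $M\to\infty$.

By Proposition 5.1, $\max_vd(v,\operatorname{pr}(v))/D$ is negligible. By (6.6), so is the mass of the vertices projecting to $X(G_k)$. Lemma 6.1 now shows that, outside a set of negligible mass, $\iota(v)$ is defined and $d(v,z_{\iota(v)})/D$ is uniformly negligible. Thus $1-\sigma$ is negligible, and by (6.6) so is $\max_iw_i$.

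Together with (6.4), this shows that the GHP distance between
$$(\mathcal T,d/D,\mu)\qquad\text{and}\qquad\Big(\mathsf T,\ d_{\mathsf T},\ \sigma^{-1}\sum_iw_i\delta_i\Big)$$
is negligible.

Fix $\varepsilon>0$. By (6.3) and compactness of the CRT, there is an $L$ independent of $M$ such that, with probability at least $1-\varepsilon-o(1)$, the tree $\mathsf T$ has a partition into $L$ sets of diameter at most $\varepsilon$. Apply the second part of (6.5) to each set. Since the number of special indices is tight and $\varepsilon$ is arbitrary, the Prokhorov distance from $\sigma^{-1}\sum_iw_i\delta_i$ to the uniform measure on $\mathsf T$ is negligible. Now (6.3) and the convergence of $\mathcal R_M$ give
$$(\mathcal T,d/D,\mu)\Rightarrow\mathrm{CRT}.$$

In particular $\operatorname{diam}(\mathcal T)/D$ is tight. Its law does not depend on the starting vertex, and the height lies between half the diameter and the diameter. Lemma 4.1 with $t=\infty$ therefore gives
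$$\mathbb P(\operatorname{diam}\mathcal T>yD)\le Ce^{-cy}.$$
So all moments converge, and $\mathbb E\,d(x,y)/D\to\sqrt{\pi/2}$. Hence $D_*\sim D$, which proves Theorem 1. ∎

## 7. Proof of Theorem 2

Let $V(\rho)$ be the volume of a ball of radius $\rho$. Let $R$ be the diameter of the graph and $d_0$ its degree. We use the following theorem of Tessera and Tointon [21].

> There are absolute constants $\varepsilon_0,C>0$ such that, in any connected locally finite vertex-transitive graph, $V(\rho)\le\varepsilon_0\rho^4$ implies $V(\rho')\le C(\rho'/\rho)^3V(\rho)$ for all $\rho'\ge\rho$.

Taking $\rho'=R$ gives
$$V(\rho)\ge c\min\{\rho^4,\ N(\rho/R)^3,\ N\}\qquad(\rho>0).\tag{7.1}$$

We convert this into a heat kernel bound by spectral embedding, as in [14]. Let $\Pi$ be the projection onto the eigenvalues of $I-P$ that are at most $\lambda$, and let $k(\lambda)$ be its rank. By transitivity, $\|\Pi\delta_x\|^2=a:=k(\lambda)/N$ and
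$$\sum_yP(x,y)\|\Pi\delta_x-\Pi\delta_y\|^2\le2\lambda a.$$
For $y$ within distance $\rho=(4d_0\lambda)^{-1/2}$ of $x$, the triangle inequality gives $\|\Pi\delta_x-\Pi\delta_y\|^2\le a$. Equivalently, $\Pi(x,y)\ge a/2$. Since $a=\sum_y\Pi(x,y)^2$, we get $a\le4/V(\rho)$. By (7.1),
$$p_t\le t\int_0^\infty e^{-\lambda t}\frac{k(\lambda)}N\,d\lambda\le C\Big(t^{-2}+\frac{(R^2/t)^{3/2}}N+\frac1N\Big).$$

To deduce (B), it remains to show $R^2\le CT$. If $N\ge R^4$, this follows from $T^2\ge N-1$. Otherwise (7.1) gives $V(R/4)\ge cN$. The distance from a fixed vertex then has variance at least $cR^2$ and Dirichlet energy at most $1$. So $T\ge1/\lambda_1\ge cR^2$.

Finally, transitive graphs satisfy the standard bound $\lambda_1\ge c/(d_0R^2)$. Hence $R=o(N^{1/4})$ implies (MF). ∎

## 8. Proof of Theorem 3

On $\mathbb Z_n^4$ we have $p_t\le C(t^{-2}+N^{-1})$, $\lambda_1\asymp n^{-2}$ and $T^2\asymp n^4\log n$. So Theorem 1 applies, with $r\asymp n^2(\log n)^{3/8}$. It remains to evaluate $D=\bar\ell/\sqrt\theta$.

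Let $\eta$ be the loop-erasure of an infinite simple random walk on $\mathbb Z^4$. Let $\rho(k)$ be the number of its edges contributed by the first $k$ steps. Let $\operatorname{Cap}(U)$ be the sum over $x\in U$ of the probability that simple random walk from $x$ never returns to $U$. It is known that, in probability,
$$\rho(k)\sim\alpha k(\log k)^{-1/3},\qquad\operatorname{Cap}(\eta[0,k])\sim\chi k(\log k)^{-2/3},\qquad\text{where }\alpha\chi=\pi^2/12.\tag{8.1}$$
These results are from [11, 12, 16]. See [13, §1.2] for this normalization and the value of $\alpha\chi$. Lemma 2.1 holds on $\mathbb Z^4$ with the same proof.

Reverse time and lift $X$ to a lazy walk $\tilde X$ on $\mathbb Z^4$, run forever. Let $\tilde\Gamma$ be the part of its loop-erasure contributed during $[h,r-h]$.

By [20, Proposition 2.12], with high probability $X$ and $\tilde X$ have the same loops in $[0,r]$. By Lemma 2.1, $\tilde X[0,r-h]$ meets $\tilde X[r,\infty)$ with probability $O(\log(r/h)/\log n)=o(1)$. So with high probability $\tilde\Gamma$ projects bijectively onto $\Gamma$.

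Put $L=2\log n\sim\log r$. By (8.1) and the monotonicity and subadditivity of capacity,
$$|\Gamma|\sim\alpha\frac r2L^{-1/3},\qquad\operatorname{Cap}(\tilde\Gamma)\sim\frac{\pi^2}{12}\,\frac r{2L}\qquad\text{in probability}.\tag{8.2}$$

We claim that
$$\operatorname{cap}_r(\Gamma)-\frac{r+1}{2N}\operatorname{Cap}(\tilde\Gamma)=o(\theta)\quad\text{in probability}.\tag{8.3}$$

Start an independent lazy walk $\tilde Y$ from $N^{-1}$ times counting measure on $\mathbb Z^4$. The second term in (8.3) is the measure of the paths whose last visit to $\tilde\Gamma$ occurs in $[0,r]$. When $\tilde\Gamma$ projects onto $\Gamma$, the first term is at most the measure of the paths that hit $\tilde\Gamma$ by time $r$. It is at least the measure of those that, in addition, hit no other $n\mathbb Z^4$-translate of $\tilde\Gamma$ by time $r$.

It therefore suffices to show that the following event has measure $o(\theta)$. There are $i,j\le r$ with $\tilde X_i=\tilde Y_j$, and there is a second pair $(i',j')$ with $i'\le r$ such that either

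- $j'>r$ and $\tilde X_{i'}=\tilde Y_{j'}$, or
- $j'\le r$ and $\tilde X_{i'}-\tilde Y_{j'}\in n\mathbb Z^4\setminus\{0\}$.

Put $s=n^2/\log^3n$, and first suppose $|i-i'|+|j-j'|\le2s$. Then either $j\ge r-2s$, or one of the walks travels distance $n/2$ within $2s$ steps. These alternatives have total measure at most
$$Crs/N+Cr^3e^{-c\log^3n}=o(\theta).$$

Otherwise, cut both walks on $[0,r]$ into $O(r/n)$ pieces of length at most $n$. By Lemma 2.1, a given pair of pieces meets with measure at most $Cn^2/(N\log n)$. Given this pair, the four remaining parts of the walks have independent random walk increments. The second pair of times is at total distance at least $s$ from these pieces. We bound its conditional probability in two cases.

- If one of its times lies inside the corresponding piece, a union bound gives $Cn(1/s+r/N)$.
- If both lie outside, Lemma 2.1 on $\mathbb Z^4$ or on the torus gives $C(\log(r/s)+r^2/N)/\log n$.

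Both bounds are $o(1)$. Summing over pairs of pieces gives $o(r^2/(N\log n))=o(\theta)$. This proves (8.3).

Lemma 4.1 and (6.1) give $\mathbb E|\Gamma|^2\le C\bar\ell^{\,2}$ and $\mathbb E\operatorname{cap}_r(\Gamma)^2\le C\theta^2$. So the asymptotics (8.2) and (8.3) pass to expectations:
$$\bar\ell\sim\alpha\frac r2L^{-1/3},\qquad\theta\sim\frac{\pi^2}{12}\,\frac{(r/2)^2}{NL}.$$
Therefore $D\sim(2\sqrt3\,\alpha/\pi)\,n^2L^{1/6}$. ∎
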